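\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{citedtheorem}{Theorem}
\renewcommand{\thecitedtheorem}{\Alph{citedtheorem}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hy}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
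\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\title{\textbf{Diameter gaps for negatively curved manifolds of large dimension}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a closed $n$-manifold with $-1\le\sec<0$ has diameter at least
$c/(n^{5/2}\log n)$, where $c>0$ is an absolute constant. The bounds in the
literature decay exponentially in $n$. For hyperbolic manifolds we obtain
$c/(n\log n)$. We also obtain the almost dimension-free bound $c/\log n$
for every hyperbolic manifold whose systole does not lie, up to logarithms,
between $n^{-2}$ and $n^{-1}$. These results are a partial answer to a
question of Gorodski, Lange, Lytchak and Mendes, who ask for a bound
independent of $n$. The proofs count the conjugates of one short closed
geodesic in the heat trace. The logarithmic bound also needs a dimension-free
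estimate for eigenvalue counting functions, which we prove by optimal transport.
\end{abstract}

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold of dimension $n\ge2$. Its
\emph{systole} $\sys M$ is the length of a shortest noncontractible loop. If
$\pi_1(M)\ne1$, then $\sys M\le2\diam M$. We study how small $\diam M$ can be
when the curvature is negative and $n$ is large. Our first result is the following.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that every closed $n$-manifold $M$
with $-1\le\sec<0$ satisfies
\[
 \diam M\ge\frac{c}{n^{5/2}\log n}.
\]
\end{theorem}

No pinching is assumed. The qualitative statement goes back to Margulis and
Gromov, and we use it to dispose of small $n$.

\begin{citedtheorem}[\cite{Gromov}; see also \cite{BK}]\label{thm:gromov}
For each $n\ge2$ there is $d_n>0$ such that every closed $n$-manifold with
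$-1\le\sec<0$ has diameter at least $d_n$.
\end{citedtheorem}

Gorodski, Lange, Lytchak and Mendes \cite{GLLM} showed that the nonzero
diameters of quotients of unit spheres $S^n$, $n\ge2$, are bounded below
independently of $n$. They asked for extensions to symmetric spaces of both
types. For irreducible spaces of compact type and fixed rank, this was
achieved by Chen, Deng and Zhang \cite{CDZ}. On the noncompact side the
problem is as follows.

\begin{question}[{\cite[Section~1.2]{GLLM}}]\label{q}
Are the diameters of all closed hyperbolic manifolds, or orbifolds, bounded
below by one positive constant?
\end{question}

For manifolds of even dimension the Gauss--Bonnet formula gives a positive
answer (Example~\ref{ex:even}). In odd dimensions, and in variable curvature,
the published estimates rest on commutator arguments of Zassenhaus and
Margulis type \cite{BK,Martin,FH,Kellerhals,AW}. They give diameter bounds
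that are exponentially small in $n$. For instance, the embedded ball of
Martin and Friedland--Hersonsky has radius $0.0025/17^{\lfloor n/2\rfloor}$.
In constant curvature we can improve Theorem~\ref{thm:main} in two ways.

\begin{theorem}\label{thm:hyp}
There is an absolute constant $c>0$ such that every closed hyperbolic
$n$-manifold has diameter at least $c/(n\log n)$.
\end{theorem}

\begin{theorem}\label{thm:log}
There is an absolute constant $c>0$ such that every closed hyperbolic
$n$-manifold $M$ satisfies
\[
 \diam M\ge\frac c{\log n}
 \qquad\text{or}\qquad
 \frac{c}{n^2\log^3n}\le\sys M<\frac1{n\log n}.
\]
\end{theorem}

Kapovich showed that the Margulis constant of $\Hy^n$ is at most $C/\sqrt n$;
see \cite[Section~5]{Bel}. The first alternative in Theorem~\ref{thm:log}
therefore lies beyond the scale of any Margulis lemma valid for all discrete
groups.

We do not settle Question~\ref{q}. A logarithm remains in
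Theorem~\ref{thm:log}, we cannot exclude its second alternative, and we do
not treat orbifolds.

The starting point is a fact familiar from Frobenius groups: the conjugates of
a nontrivial malnormal subgroup of a finite group cover at least half of the
group. We replace counting by the heat trace. If $M$ is small, the trace is
close to $1$. A closed geodesic with holonomy $A$ contributes, through its
powers, an average of the numbers $\det(1-A^k)^{-1}$. If the geodesic is short
enough, this average is too large. To estimate it we adapt the Fej\'er kernel
argument that Blanksby and Montgomery \cite{BM} applied to Lehmer's problem.

For Theorem~\ref{thm:log} the heat trace need not be close to $1$. Here the
Selberg trace formula shows that the eigenvalue counting function grows at
most linearly over a range of frequencies. We prove that such slow growth
forces the number of eigenvalues to be polynomial in $n$
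(Proposition~\ref{prop:slow}), and this suffices for the count.

Section~\ref{sec:prelim} collects facts about heat kernels and the trace
formula. The two main estimates are in Section~\ref{sec:analytic}. Variable
curvature is treated in Section~\ref{sec:variable} and constant curvature in
Section~\ref{sec:hyp}. Section~\ref{sec:final} completes the proofs and
contains the examples.

\section{Preliminaries}\label{sec:prelim}

Throughout, $D=\diam M$ and $\rho=(n-1)/2$. The letters $c,C$ denote positive
absolute constants, unless stated otherwise, and ``$n$ large'' means larger
than an absolute constant. Let $0=\lambda_0<\lambda_1\le\cdots$ be the Laplace
eigenvalues of $M$, and put
\[
 \Theta(t)=\sum_je^{-t\lambda_j},\qquad N(S)=\#\{j:\lambda_j\le S^2\}.
\]

\subsection{Heat kernels}

\begin{lemma}\label{lem:upper}
If $\Ric\ge-(n-1)$ and $0<t\le1/(n-1)$, then $\Theta(t)\le e^{2D^2/t}$.
\end{lemma}

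\begin{proof}
Let $P_\tau$ be the heat semigroup, with $\tau=t/2$. Wang's Harnack inequality
\cite{Wang} states that, for $f\ge0$ and $\kappa=n-1$,
\[
 (P_\tau f(x))^2\le P_\tau(f^2)(y)\,
 \exp\frac{\kappa\,d(x,y)^2}{1-e^{-2\kappa\tau}}.
\]
Since $2\kappa\tau\le1$, the exponent is at most $D^2/\tau$. Average over $y$
and take $f=p_\tau(x,\cdot)$, where $p$ is the heat kernel. This gives
$p_t(x,x)\le e^{2D^2/t}/\vol M$. Now integrate over $x$.
\end{proof}

\begin{lemma}\label{lem:lower}
On a complete manifold of dimension $n\ge3$ with $\Ric\ge-(n-1)$, the heat
kernel satisfies
\[
 p_t(x,y)\ge(4\pi t)^{-n/2}
 \exp\Bigl(-\frac{r^2}{4t}-\frac{\rho r^2}6-\rho^2t\Bigr),\qquad r=d(x,y).
\]
On $\Hy^n$ we also have $p_t(x,x)\le(4\pi t)^{-n/2}$.
\end{lemma}

\begin{proof}
By the comparison theorem of Cheeger and Yau \cite{CY}, it is enough to work
on $\Hy^n$. Put $E=(4\pi t)^{-n/2}e^{-r^2/4t}$ and
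$u=e^{-\rho^2t}(r/\sinh r)^\rho E$. A direct computation gives
\[
 (\Delta-\partial_t)u=\rho(\rho-1)\bigl(r^{-2}-\sinh^{-2}r\bigr)u\ge0,
 \qquad(\Delta-\partial_t)E\le0.
\]
Both functions start from the Dirac mass, so $u\le p_t\le E$. Finally,
$\sinh r\le re^{r^2/6}$.
\end{proof}

A subgroup $T\subset\Gamma$ is \emph{malnormal} if $gTg^{-1}\cap T=1$ for all
$g\notin T$. Suppose that $\sec<0$ and that $a\in\Gamma=\pi_1(M)$ is
represented by a systole. Then $\langle a\rangle$ is the full stabilizer of
the axis of $a$. Since every nontrivial element has exactly one axis,
$\langle a\rangle$ is infinite and malnormal.

\begin{lemma}\label{lem:class}
Let $T=\langle a\rangle\subset\pi_1(M)$ be infinite and malnormal, and let
$\tilde p_t$ be the heat kernel of the universal cover $\widetilde M$. Then
\[
 \Theta(t)\ge\sum_{k\ne0}\int_{T\backslash\widetilde M}\tilde p_t(x,a^kx)\,dx.
\]
\end{lemma}

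\begin{proof}
For a fundamental domain $\Omega$ we have
$\Theta(t)=\sum_{\gamma\in\Gamma}\int_\Omega\tilde p_t(x,\gamma x)\,dx$.
By malnormality, the elements $g^{-1}a^kg$ with $k\ne0$ and
$g\in T\backslash\Gamma$ are distinct. The term of $g^{-1}a^kg$ equals
$\int_{g\Omega}\tilde p_t(x,a^kx)\,dx$, and the sets $g\Omega$ form a
fundamental domain for $T$.
\end{proof}

\subsection{The trace formula}

Let $M=\Gamma\backslash\Hy^n$. Write $\lambda_j=\rho^2+s_j^2$ with
$s_j\in[0,\infty)\cup i[0,\rho]$. An element $\gamma\ne1$ has a translation
length $\ell_\gamma$ and a rotation part $A_\gamma\in O(n-1)$. Let
$\ell_\gamma^0$ be the length of its primitive root, and put
\[
 J(\gamma)=\det\bigl((1-A_\gamma)^T(1-A_\gamma)+4\sinh^2(\ell_\gamma/2)\bigr)^{1/2}.
\]
Let $g$ be an even smooth function whose derivatives all decay faster than any
exponential, and let $\hat g(s)=\int g(x)e^{isx}dx$. The Selberg trace formula
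\cite[Chapter~XI]{Chavel} reads
\begin{equation}\label{eq:trace}
 \sum_j\hat g(s_j)=I(g)+G(g),
\end{equation}
where
\[
 I(g)=\vol M\int_0^\infty\hat g\,dm,\qquad
 G(g)=\sum_{[\gamma]\ne1}\frac{\ell^0_\gamma\,g(\ell_\gamma)}{J(\gamma)}.
\]
The last sum runs over conjugacy classes. The Plancherel measure $m$ is
positive, and $\int e^{-t(\rho^2+s^2)}dm(s)$ is the diagonal value of the heat
kernel of $\Hy^n$.

\begin{lemma}\label{lem:identity}
If $D\le1$ and $0\le\hat g(s)\le Be^{-\tau s^2}$ for real $s$, then
\[
 0\le I(g)\le Be^{\tau\rho^2}\Bigl(\frac{2eD^2}{n\tau}\Bigr)^{n/2}.
\]
\end{lemma}

\begin{proof}
Lemma~\ref{lem:lower} gives
$\int\hat g\,dm\le Be^{\tau\rho^2}(4\pi\tau)^{-n/2}$. The volume of $M$ is at
most that of a hyperbolic ball of radius $D$, which is at most
$(2\pi e/n)^{n/2}(2D)^n$.
\end{proof}

\section{Analytic and metric estimates}\label{sec:analytic}

\subsection{Powers of an orthogonal matrix}

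For $A\in O(n-1)$ define
\[
 w(A)=\det\bigl((1-A)^T(1-A)+n^{-2}\bigr)^{-1/2}.
\]
The next lemma uses the positivity argument of \cite{BM}, with an extra weight
that makes the average large.

\begin{lemma}\label{lem:powers}
Let $b,K$ be positive integers with $2b^2<n$ and $K\ge72\,b\,n\log n$. Then
every $A\in O(n-1)$ satisfies
\[
 \sum_{0<|k|<K}w(A^k)\ge\frac{e^{b/8}}{18\,b^2}\,K.
\]
For $b=200$ the right side exceeds $10^4K$.
\end{lemma}

\begin{proof}
Let $q\in(0,1)$ solve $(1-q)^2=q/n^2$. Then $q\ge e^{-1/n}$ and
$1-q\ge1/(2n)$. For $|z|=1$ we have $|1-z|^2+n^{-2}=|1-qz|^2/q$. If
$z_1,\dots,z_{n-1}$ are the eigenvalues of $A$, it follows that
$w(A^k)\ge\frac12e^{f(k)}$, where
\[
 f(k)=-\sum_i\log|1-qz_i^k|=\sum_i\sum_{j\ge1}\frac{q^j}j\Rea z_i^{jk},
 \qquad f(0)\le2n\log n.
\]

Say that $u:\Z\to\R$ has \emph{positive type} if
$u(k)=\sum_\nu c_\nu\Rea\zeta_\nu^k$ with $|\zeta_\nu|=1$ and summable
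$c_\nu\ge0$. Such functions are closed under products. Put
\[
 \langle u\rangle=\frac1K\sum_{|k|<K}\Bigl(1-\frac{|k|}K\Bigr)u(k).
\]
The Fej\'er kernel is nonnegative. Hence, for $u$ of positive type,
$\langle u\rangle$ is at least the sum of the $c_\nu$ with $\zeta_\nu=1$.

Let $s(k)=\sum_{i\le2b^2}\Rea z_i^k$. Both $s$ and $f-qs$ have positive type.
The diagonal terms of $s^2$ show that $v:=\langle s^2\rangle\ge b^2$. Put
$W=\langle(b+s)^2\rangle$. Then
\[
 2b^2\le W\le4v,\qquad
 \langle(b+s)^2f\rangle\ge q\langle(b+s)^2s\rangle\ge2qbv\ge bv.
\]
Consider the probability weights
\[
 \pi(k)=\Bigl(1-\frac{|k|}K\Bigr)\frac{(b+s(k))^2}{KW},\qquad|k|<K.
\]
They satisfy $\sum\pi(k)f(k)\ge b/4$. Since $|s|\le2b^2$, they also satisfy
$\pi(k)\le9b^2/(2K)$. By the hypothesis on $K$, we get $\pi(0)\le1/2$ and
$\pi(0)f(0)\le b/8$. Jensen's inequality now gives
$\sum_{k\ne0}\pi(k)e^{f(k)}\ge\frac12e^{b/8}$. The upper bound for $\pi(k)$
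finishes the proof.
\end{proof}

\subsection{Eigenvalue counting functions of slow growth}

\begin{proposition}\label{prop:slow}
For every $C_0\ge1$ there are $\Lambda_*,C_*$, depending only on $C_0$, with
the following property. Let $M$ be a closed $n$-manifold with $\sec\ge-1$ and
$D\le1$, and let $S\ge n$. If
\[
 N(\Lambda S)\le C_0\Lambda N(S)\qquad\text{for }1\le\Lambda\le\Lambda_*,
\]
then $N(S)\le S^{C_*}$.
\end{proposition}

We first recall two facts about the Wasserstein distances $W_1,W_2$. Let
$\mu=\varrho\vol$ and $\nu$ be probability measures with bounded densities,
and write $\Ent\mu=\int\varrho\log\varrho$.

By \cite{McCann}, there is a Lipschitz function $\psi$ such that
$T=\exp\nabla\psi$ sends $\mu$ to $\nu$ along minimizing geodesics, with
$W_2(\mu,\nu)^2=\int|\nabla\psi|^2d\mu$. The map $T$ is injective off a
$\mu$-null set. It is also optimal for $h\mu$ and its image whenever $h\ge0$
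is bounded.

If $\Ric\ge-n$ and $\varrho\in W^{1,1}$, then
\begin{equation}\label{eq:tangent}
 \Ent\nu\ge\Ent\mu+\int\ip{\nabla\varrho}{\nabla\psi}\,d\!\vol
 -\frac n2\int|\nabla\psi|^2d\mu;
\end{equation}
see \cite{OV,CMS} and \cite[Theorem~23.14]{Villani}. By homogeneity,
\eqref{eq:tangent} holds for any two such measures of equal mass.

\begin{proof}[Proof of Proposition~\ref{prop:slow}]
In this proof all constants depend only on $C_0$. Put $N=N(S)$. We construct
at least $cN$ disjointly supported measures and show that they form a doubling
space for $W_2$.

\medskip\noindent\emph{Step 1. Disjoint domains.}
We use the spectral embedding, as in \cite{LOT}. Let $F:M\to\R^N$ have as its
components the first $N$ orthonormal eigenfunctions. One of them is constant,
so $u=F/|F|$ is defined everywhere. The measure $\sigma=|F|^2\vol$ has mass
$N$, and for unit vectors $e$,
\begin{equation}\label{eq:iso}
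 \int\ip ue^2d\sigma=1,\qquad
 \int\bigl(|\nabla|F||^2+|F|^2|\nabla u|^2\bigr)\,d\!\vol\le NS^2.
\end{equation}
For an integer $p\ge1$, the map $F_p=|F|\,u^{\otimes p}$ has squared $L^2$
norm $N$ and energy at most $pNS^2$. Let $\mathcal K$ be the positive operator
with kernel $\ip{F_p(x)}{F_p(y)}$. Let $\Pi$ be the spectral projection for
$[0,2pS^2]$. The energy bound gives $\tr(\mathcal K\Pi)\ge N/2$, and the
hypothesis gives $\operatorname{rank}\Pi\le C_0\sqrt{2p}\,N$. By the
Cauchy--Schwarz inequality,
\[
 \iint\ip{u(x)}{u(y)}^{2p}d\sigma\,d\sigma=\tr\mathcal K^2
 \ge\frac N{4C_0\sqrt{2p}}.
\]

Let $\vartheta(x,y)$ be the angle between the lines through $u(x)$ and $u(y)$,
and let $B(x,r)$ denote the balls of this pseudometric. By \eqref{eq:iso}, the
pairs with $\vartheta>1/8$ contribute at most $N\cos^{2p-2}(1/8)$ to the
integral. Fixing a large $p$, we obtain
$\int\sigma(B(x,1/8))\,d\sigma(x)\ge c_1N$.

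Again by \eqref{eq:iso}, balls of radius $1/2$ have mass at most $2$. So the
set of $x$ with $\sigma(B(x,1/8))\ge c_1/2$ has mass at least $c_1N/4$. It
therefore contains at least $c_1N/8$ points $x_i$ that are $1/2$-separated.
Let $\chi$ be an $8$-Lipschitz cutoff equal to $1$ on $[0,1/8]$ and to $0$
beyond $1/4$. The functions $|F|\,\chi(\vartheta(\cdot,x_i))$ vanish outside
the disjoint open sets $U_i=\{\vartheta(\cdot,x_i)<1/4\}$. Each has squared
norm at least $c_1/2$, and their total energy is at most $128NS^2$.

Write $\nu_1(U)\le\nu_2(U)\le\cdots$ for the Dirichlet eigenvalues of an open
set $U$. Keeping the half of the sets with least energy, we have at least
$c_2N$ disjoint open sets with $\nu_1(U_i)\le C_1S^2$, where $C_1\ge1$.

\medskip\noindent\emph{Step 2. Cells.}
Put $\Lambda'=\sqrt{2C_1}$. Let $\Lambda''>\Lambda'$ be a constant to be fixed
in Step~4, and let $\Lambda_*=\max\{\sqrt{2p},\Lambda''\}$. Since the $U_i$
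are disjoint, together they have at most $N(\Lambda S)$ Dirichlet eigenvalues
in $[0,\Lambda^2S^2]$. After discarding at most half of them, we may assume that
\begin{equation}\label{eq:good}
 \#\{j:\nu_j(U_i)\le\Lambda^2S^2\}\le4C_0\Lambda/c_2
 \qquad\text{for }\Lambda=\Lambda',\Lambda''.
\end{equation}

Every open set $V$ contains two disjoint open sets with $\nu_1\le\nu_2(V)$.
If a second eigenfunction changes sign, take the sets where it is positive and
negative. Otherwise take the sets where it and a nonnegative first
eigenfunction orthogonal to it are nonzero.

Fix $k$ with $2^k>4C_0\Lambda'/c_2$. Starting from $U_i$, split in this way
for as long as $\nu_2-\nu_1<C_1S^2/k$. If $k$ full rounds were possible, we
would obtain $2^k$ disjoint subsets with $\nu_1\le2C_1S^2$, contrary to
\eqref{eq:good}. Hence $U_i$ contains an open set $V_i$ with
\[
 \nu_1(V_i)\le2C_1S^2,\qquad\nu_2(V_i)-\nu_1(V_i)\ge C_1S^2/k.
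\]
Let $f_i\ge0$ be its normalized first eigenfunction, which is bounded. Put
$\varrho_i=f_i^2$, and call $\mu_i=\varrho_i\vol$ a \emph{cell}. There are at
least $c_2N/2$ cells, and they are mutually singular.

For bounded $h\in H^1(M)$ we have the ground state identity
\begin{equation}\label{eq:ground}
 \int|\nabla(hf_i)|^2-\nu_1(V_i)\int(hf_i)^2=\int|\nabla h|^2d\mu_i.
\end{equation}
It yields the Poincar\'e inequality in \eqref{eq:cell} below. Applying that
inequality to $\log\max\{f_i,\delta\}$ and letting $\delta\to0$ gives the last
estimate in
\begin{equation}\label{eq:cell}
 \Var_{\mu_i}h\le\frac C{S^2}\int|\nabla h|^2d\mu_i,\qquad
 \int\frac{|\nabla\varrho_i|^2}{\varrho_i}\,d\!\vol\le CS^2,\qquad
 \Var_{\mu_i}\log\varrho_i\le C.
\end{equation}
These constants do not depend on $\Lambda''$.

\medskip\noindent\emph{Step 3. Distances between cells.}
Since $nW_2\le S$, the estimates \eqref{eq:tangent} and \eqref{eq:cell} give
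\begin{equation}\label{eq:hwi}
 \Ent\mu_i-\Ent\nu\le CS\,W_2(\mu_i,\nu).
\end{equation}
Suppose that $m$ cells have mutual $W_2$-distances at most $r$, and let $\nu$
be their average. Then $W_2(\mu_i,\nu)\le r$, and $\Ent\nu$ is the average of
their entropies minus $\log m$. Averaging \eqref{eq:hwi} gives
\begin{equation}\label{eq:cluster}
 m\le e^{CSr}.
\end{equation}

A Poincar\'e inequality implies exponential concentration \cite{GM}. So there
is $r_0=C\log S/S$ such that a $1$-Lipschitz function differs from its
$\mu_i$-mean by at least $r_0$ with $\mu_i$-probability at most $S^{-2}$.
Put $W=W_1(\mu_i,\mu_j)$, and let $X$ be a closed set with $\mu_i(X)>S^{-2}$.
Then $d(\cdot,X)$ has $\mu_i$-mean at most $r_0$, and hence $\mu_j$-mean at
most $r_0+W$. Thus every closed set $X$ satisfies
\[
 \mu_i(X)\le\mu_j\{d(\cdot,X)\le W+2r_0\}+S^{-2}.
\]
By Strassen's theorem \cite{Strassen}, there is a coupling under which the
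distance exceeds $W+2r_0$ with probability at most $S^{-2}$. As $D\le1$, we obtain
\begin{equation}\label{eq:w12}
 W_2(\mu_i,\mu_j)\le W_1(\mu_i,\mu_j)+r_1,\qquad r_1=2r_0+1/S.
\end{equation}

\medskip\noindent\emph{Step 4. Doubling.}
Let $8r_1\le r\le1$, and fix a cell $\mu_0$. We claim that there is a constant
$m_0$ such that, among any $m_0$ cells within $W_2$-distance $r$ of $\mu_0$,
two are within distance $r/4$ of each other.

Let $T_j=\exp\nabla\psi_j$ be the optimal map from $\mu_0$ to such a cell
$\mu_j$, normalized by $\int\psi_jd\mu_0=0$. Let $h$ be Lipschitz with
$0\le h\le2$. The image of $h\mu_0$ has density $(h\circ T_j^{-1})\varrho_j$.
Applying \eqref{eq:tangent} to $h\mu_0$ therefore gives
\[
 \int\ip{\nabla(h\varrho_0)}{\nabla\psi_j}\,d\!\vol
 \le\int h\Bigl(\log\varrho_j\circ T_j-\log\varrho_0
 +\frac n2|\nabla\psi_j|^2\Bigr)d\mu_0.
\]
By \eqref{eq:cell}, each $\log\varrho_i$ is within $C$ of $\Ent\mu_i$ in
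$L^1(\mu_i)$. By \eqref{eq:hwi}, $|\Ent\mu_j-\Ent\mu_0|\le CSr$. Since
$Sr\ge1$, the right side is at most $CSr$. Also
$|\int h\ip{\nabla\varrho_0}{\nabla\psi_j}\,d\!\vol|\le CSr$ by \eqref{eq:cell}.
Replacing $h$ by $1\pm h$, we conclude that
\begin{equation}\label{eq:weak}
 \Bigl|\int\ip{\nabla h}{\nabla\psi_j}\,d\mu_0\Bigr|\le C_2Sr
 \qquad\text{for Lipschitz $h$ with }|h|\le1.
\end{equation}
The constant $C_2$ does not depend on $\Lambda''$.

Choose $\eta>0$ with $\sqrt{2C_2}\,\eta^{1/4}+6\eta^{1/2}\le1/16$, and fix
$\Lambda''$ with $\Lambda''^2-2C_1\ge\eta^{-2}$. By \eqref{eq:ground}, each
$\psi_jf_0$ lies within $\eta r/S$, in $L^2$, of the span of the Dirichlet
eigenfunctions of $V_0$ with eigenvalue at most $\Lambda''^2S^2$. This span
has bounded dimension by \eqref{eq:good}. Moreover,
$\|\psi_jf_0\|_2\le Cr/S$ by \eqref{eq:cell}. So, if $m_0$ is large enough,
two of the potentials have a difference $\phi=\psi_i-\psi_j$ with
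$\|\phi\|_{L^2(\mu_0)}\le3\eta r/S$.

We now pass from potentials to their gradients; compare \cite{DM}. Put
$\alpha=\sqrt\eta\,r/S$, and use \eqref{eq:weak} with $h$ equal to
$\phi/\alpha$ truncated at $\pm1$. Together with Chebyshev's inequality, this gives
\[
 \int_{|\phi|<\alpha}|\nabla\phi|^2d\mu_0\le2C_2\sqrt\eta\,r^2,\qquad
 \mu_0\{|\phi|\ge\alpha\}\le9\eta.
\]
Since $\|\nabla\phi\|_{L^2(\mu_0)}\le2r$, it follows that
$\int|\nabla\phi|\,d\mu_0\le r/16$. Toponogov's theorem gives
$d(T_ix,T_jx)\le2|\nabla\phi(x)|$, because $\sec\ge-1$ and $D\le1$. Hence
$W_1(\mu_i,\mu_j)\le r/8$, and \eqref{eq:w12} proves the claim.

\medskip\noindent\emph{Step 5. Counting.}
By Step~4, a family of cells of $W_2$-diameter at most $r\in[8r_1,1]$ is a
union of $m_0$ families of diameter at most $r/2$. Start with all the cells
and $r=1$. After at most $\log_2S$ rounds, every family has diameter at most
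$8r_1$, and so has at most $S^C$ members by \eqref{eq:cluster}. Thus
$c_2N/2\le m_0^{\log_2S}S^C$, which proves the proposition.
\end{proof}

\section{The case of variable curvature}\label{sec:variable}

The sign of the curvature enters Theorem~\ref{thm:main} only through the two
hypotheses of the next statement.

\begin{theorem}\label{thm:malnormal}
Let $n$ be large, and let $M$ be a closed $n$-manifold with $|\sec|\le1$.
Suppose that $M$ has a closed geodesic of length $\ell$ such that
\begin{enumerate}
\item its class $a$ generates an infinite malnormal subgroup of $\pi_1(M)$;
\item the normal exponential map of its lift to $\widetilde M$ is injective on
vectors of length less than $1$.
\end{enumerate}
Then $D\ge c\,n^{-3/2}$ or $\ell\ge c/(n^{5/2}\log n)$.
\end{theorem}

\begin{proof}
A parallel normal frame along the lift gives injective Fermi coordinates
\[
 \Phi:\R\times\{v\in\R^{n-1}:|v|<1\}\longrightarrow\widetilde M,\qquad
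 a\,\Phi(s,v)=\Phi(s+\ell,Av),
\]
with $A\in O(n-1)$. For $\xi=(\xi_0,\xi')\in\R\times\R^{n-1}$, the vector
$d\Phi_{(s,v)}\xi$ is the value $Y(1)$ of a Jacobi field. In a parallel frame
it satisfies $Y(0)=(\xi_0,0)$, $Y'(0)=(0,\xi')$ and $|Y''|\le|v|^2|Y|$. It
follows first that $|Y|\le2|\xi|$ on $[0,1]$, and then that
$|Y(1)-\xi|\le|v|^2|\xi|$. Hence
\begin{equation}\label{eq:fermi}
 (1-|v|^2)|\xi|\le|d\Phi_{(s,v)}\xi|\le(1+|v|^2)|\xi|.
\end{equation}

Put $t=1/(25n^3)$ and $K=\lfloor\sqrt t/\ell\rfloor$. Suppose that the
conclusion fails for a sufficiently small $c$. Then $D^2\le t/2$ and
$K\ge14400\,n\log n$. In particular, $K\ge\sqrt t/(2\ell)$, and
$\Theta(t)\le e$ by Lemma~\ref{lem:upper}.

Fix $0<|k|<K$, and put $Q(v)=|v-A^kv|^2+n^{-2}|v|^2$. The Gaussian measure
$e^{-Q/4t}dv$ has total mass $(4\pi t)^{(n-1)/2}w(A^k)$, and $Q$ has mean
$2(n-1)t$ with respect to it. By Markov's inequality, at least half of its
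mass lies in $\{Q\le4nt\}$. On this set $|v|^2\le4/25$.

For such $v$, put $x=\Phi(s,v)$. Join $(s,v)$ to $(s+k\ell,A^kv)$ by a straight
segment and use \eqref{eq:fermi}. Since $k^2\ell^2\le t$, we get
\[
 d(x,a^kx)^2\le(1+3|v|^2)\bigl(t+|v-A^kv|^2\bigr)
 \le t+|v-A^kv|^2+15nt|v|^2\le10nt.
\]
The Jacobian of $\Phi$ is at least $(1-|v|^2)^n\ge e^{-2n|v|^2}$. By
Lemma~\ref{lem:lower}, its product with $\tilde p_t(x,a^kx)$ is at least
\[
 e^{-3}(4\pi t)^{-n/2}\exp\Bigl(-\frac{|v-A^kv|^2}{4t}-6n|v|^2\Bigr)
 \ge e^{-3}(4\pi t)^{-n/2}e^{-Q(v)/4t}.
\]
Here we used $n^{-2}/(4t)=25n/4$. The region $0\le s<\ell$ injects into
$\langle a\rangle\backslash\widetilde M$. Integrating over it gives
\[
 \int_{\langle a\rangle\backslash\widetilde M}\tilde p_t(x,a^kx)\,dx
 \ge\frac{\ell\,w(A^k)}{150\sqrt t}.
\]
Lemma~\ref{lem:class} and Lemma~\ref{lem:powers} with $b=200$ now yield
$\Theta(t)\ge10^4K\ell/(150\sqrt t)>30$, a contradiction.
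\end{proof}

\section{The hyperbolic manifolds}\label{sec:hyp}

In this section $M$ is hyperbolic and $n$ is large. Put $\ell=\sys M$, and let
$a$ be the class of a systole, with rotation part $A$. The powers of $a$ are
pairwise nonconjugate. If $|k|\ell\le1/(2n)$, then $1/J(a^k)\ge w(A^k)$.
Consequently, for $g\ge0$ and $K\ell\le1/(2n)$,
\begin{equation}\label{eq:one}
 G(g)\ge\ell\sum_{0<|k|<K}g(k\ell)\,w(A^k).
\end{equation}

\subsection{Diameter below $1/n$}

\begin{proposition}\label{prop:two}
If $D\le1/(10n)$, then
\[
 \frac c{n^2\log n}\le\sys M\le\frac{700D}n.
\]
\end{proposition}

\begin{proof}
Put $t=n^{-2}$. Lemma~\ref{lem:upper} gives $\Theta(t)\le e^{1/50}$. In
particular $\lambda_1>n^2$, so all $s_j$ other than $s_0=i\rho$ are real.

For the lower bound, take $g(x)=(4\pi t)^{-1/2}e^{-\rho^2t-x^2/4t}$. Then the
left side of \eqref{eq:trace} is $\Theta(t)$, and $g\ge n/5$ on
$|x|\le1/(2n)$. Let $K=\lfloor1/(2n\ell)\rfloor$. If $K\ge14400\,n\log n$, then
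\eqref{eq:one} and Lemma~\ref{lem:powers} give
$\Theta(t)\ge10^4Kn\ell/5\ge500$. So $K<14400\,n\log n$, as required.

For the upper bound we use the linear programming method of \cite{CE}, which
was carried over to the trace formula in \cite{FP}. The function
\[
 \varphi(x)=\frac1{1-x^2}\Bigl(\frac{\sin\pi x}{\pi x}\Bigr)^2
\]
is nonpositive for $|x|\ge1$. Its transform is
$\hat\varphi(s)=1-(|s|-\sin|s|)/2\pi$ for $|s|\le2\pi$, and zero elsewhere.
Thus $0\le\hat\varphi\le\hat\varphi(0)=1$. Put $L=700D/n$ and
$g(x)=\varphi(x/L)e^{-n^2x^2/4}$. Suppose that $\ell\ge L$. Then $G(g)\le0$.

Let $Y$ be a centred Gaussian variable of variance $n^2/2$, and put
$R=2\pi/L$. Note that $R\ge cn^2$. For real $s$,
\[
 0\le\hat g(s)=L\,\E\,\hat\varphi(L(s-Y))
 \le Le^n\,\E\,e^{-n(s-Y)^2/R^2}\le Le^ne^{-ns^2/(2R^2)}.
\]
Lemma~\ref{lem:identity} gives $I(g)\le eL(2e^{3/2}DR/n)^n\le eL\,10^{-n}$.
On the other hand,
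\[
 \hat g(i\rho)=L\int\varphi(x)\,e^{-n^2L^2x^2/4}\cosh(\rho Lx)\,dx.
\]
The factor multiplying $\varphi$ is at most $e^{1/4}$. Since $nL\le70/n$, it
tends to $1$ uniformly on bounded sets as $n\to\infty$. Hence
$\hat g(i\rho)\ge L/2$. All other spectral terms are nonnegative, and this
contradicts \eqref{eq:trace}.
\end{proof}

\subsection{Diameter below $1/\log n$}

We need test functions that decay like $e^{-n|x|}$ and whose frequencies are
essentially of order $n\log n$. With $j_0=\lfloor\log_2n\rfloor$, put
\[
 H(x)=e^{-nx^2}\prod_{j=0}^{j_0}
 \Bigl(\frac{\sin(2^{-j}enx)}{2^{-j}enx}\Bigr)^{2^{j+1}},
 \qquad R_0=16en(j_0+1).
\]
For $2^j\le n|x|\le2^{j+1}$, the $j$th factor is at most $e^{-n|x|}$. For
$|x|\ge1$ the Gaussian factor has the same bound. Thus
$0\le H(x)\le e^{1-n|x|}$. Also $H$ is the characteristic function of a
symmetric variable $Y=U+Z$, where $|U|\le R_0/8$ and $Z$ is a centred Gaussian
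of variance $2n$. Note that $60\,n\log n\le R_0\le Cn\log n$.

Let $\beta(x)=4(x-\sin x)/x^3$. This function is comparable to $(1+x^2)^{-1}$,
and $\hat\beta(s)=2\pi(1-|s|)_+^2$. For $R\ge R_0$ define
\[
 g_R(x)=R\,\beta(Rx)H(x)\ge0,\qquad\text{so that}\qquad
 \hat g_R(s)=2\pi\,\E\bigl(1-|s-Y|/R\bigr)_+^2\quad(s\in\R).
\]
Finally, put $S=3R_0$.

\begin{lemma}\label{lem:tests}
Let $R\ge R_0$ and $DR\le n/1000$. Then
\[
 G(g_R)\ge\tfrac17N(R/2),\qquad G(g_{R_0})\le20N(S).
\]
\end{lemma}

\begin{proof}
For real $s$ we have $0\le\hat g_R(s)\le2\pi$. Since $|Y|\le R/4$ with
probability at least $1/2$, we have $\hat g_R(s)\ge1/6$ for $|s|\le R/2$. For
$|s|\ge2R$, the event $|s-Y|<R$ forces $|Z|\ge7|s|/16$. Hence
\begin{equation}\label{eq:tail}
 \hat g_R(s)\le4\pi e^{-s^2/(30n)}\qquad(|s|\ge2R).
\end{equation}
For $s\in i[0,\rho]$, the positivity of $g_R$ and the decay of $H$ give
$1/6\le\hat g_R(s)\le2\pi e$.

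It follows that $\sum_j\hat g_R(s_j)\ge N(R/2)/6$. It also follows that
$\hat g_R(s)\le4\pi e^{4n}e^{-ns^2/R^2}$ for all real $s$. By
Lemma~\ref{lem:identity},
\[
 0\le I(g_R)\le4\pi\bigl(e^5\sqrt{2e}\,DR/n\bigr)^n\le2^{-n}.
\]
This proves the first inequality.

For the second, the terms with $s_j$ imaginary or $s_j\le2R_0$ contribute at
most $2\pi e\,N(S)$ to $\sum_j\hat g_{R_0}(s_j)$. By \eqref{eq:tail} and
Lemma~\ref{lem:upper}, the remaining terms contribute at most
\[
 4\pi e^{-R_0^2/(15n)}e^{\rho^2/(60n)}\,\Theta\bigl(1/(60n)\bigr)
 \le4\pi e^{121n-R_0^2/(15n)}\le1.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:window}
If $c$ is sufficiently small and $D\le c/\log n$, then
\[
 \frac c{n^2\log^3n}\le\sys M<\frac1{n\log n}.
\]
\end{proposition}

\begin{proof}
For any fixed absolute constant $\Lambda\ge1$, we can choose $c$ so small that
Lemma~\ref{lem:tests} applies to all $R\in[R_0,6\Lambda R_0]$. Put
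$R=6\Lambda R_0$, so that $R/2=\Lambda S$. The estimate for $\beta$ gives
\begin{equation}\label{eq:compare}
 g_R(x)\le C\Lambda\,g_{R_0}(x)\quad\text{for all }x,\qquad
 g_R(x)\le\frac C\Lambda\,g_{R_0}(x)\quad\text{for }|x|\ge1/R_0.
\end{equation}

Suppose that $\ell\ge1/(n\log n)$. Then every closed geodesic is longer than
$1/R_0$. Lemma~\ref{lem:tests} and the second part of \eqref{eq:compare} give
$N(S)\le N(\Lambda S)\le CN(S)/\Lambda$. This is impossible for large
$\Lambda$, which proves the upper bound.

The first part of \eqref{eq:compare} gives $N(\Lambda S)\le C_0\Lambda N(S)$
with an absolute constant $C_0$. Let $\Lambda_*$ be the corresponding constant
of Proposition~\ref{prop:slow}. For small $c$ the inequality holds for all
$\Lambda\in[1,\Lambda_*]$. Therefore
\[
 G(g_{R_0})\le20N(S)\le n^{C_3}
\]
for an absolute constant $C_3$.

For $|x|\le1/R_0$ we have $H(x)\ge1-x^2\E Y^2/2\ge1/2$, and hence
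$g_{R_0}(x)\ge c'R_0$ with $c'>0$ absolute. Put $K=\lfloor1/(R_0\ell)\rfloor$
and $b=\lceil8(C_3+1)\log n\rceil$. If $K\ge72\,b\,n\log n$, then \eqref{eq:one}
and Lemma~\ref{lem:powers} give
\[
 G(g_{R_0})\ge c'R_0\ell K\,\frac{e^{b/8}}{18b^2}
 \ge\frac{c'\,n^{C_3+1}}{36b^2}.
\]
This is a contradiction for large $n$. So $K<72\,b\,n\log n$, which is the
lower bound for $\ell$.
\end{proof}

\section{Proof of the main theorems and examples}\label{sec:final}

By Theorem~\ref{thm:gromov}, finitely many dimensions can be absorbed into the
constant $c$ in each of the three theorems. We may thus assume that $n$ is large.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A systole of $M$ has length $\ell\le2D$, and its class generates an infinite
malnormal subgroup. Since $\sec<0$, the normal exponential map of its lift is
a diffeomorphism. Both alternatives of Theorem~\ref{thm:malnormal} then give
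$D\ge c/(n^{5/2}\log n)$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:hyp} and~\ref{thm:log}]
If $D\le1/(10n)$, the two inequalities of Proposition~\ref{prop:two} give
$D\ge c/(n\log n)$. Otherwise there is nothing to prove for
Theorem~\ref{thm:hyp}. Theorem~\ref{thm:log} is Proposition~\ref{prop:window}.
\end{proof}

We close with the even-dimensional case, and with an example showing that
Theorem~\ref{thm:malnormal} cannot be made dimension-free.

\begin{example}\label{ex:even}
Let $M$ be hyperbolic of even dimension. Then
$\vol M=\frac12|\chi(M)|\vol S^n$, which is at least the volume of a
hemisphere. Comparing $M$ with a hyperbolic ball of radius $D$ gives
\[
 \int_0^{\sinh D}\frac{u^{n-1}\,du}{\sqrt{1+u^2}}
 \ge\int_0^1\frac{u^{n-1}\,du}{\sqrt{1-u^2}}.
\]
Hence $\sinh D>1$. For manifolds, Question~\ref{q} is therefore a question
about odd dimensions.
\end{example}

\begin{example}\label{ex:sol}
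We use solvmanifolds of the kind discussed in \cite{BK}. Let $n=2k+1$, and let
$B\in SL_{2k}(\Z)$ be the companion matrix of $x^{2k}-3x^k+1$. Its eigenvalues
are distinct and have moduli $e^{\pm\theta}$, where
$\theta=k^{-1}\log\frac{3+\sqrt5}2$. Write $\R^{2k}=V_+\oplus V_-$, with inner
products for which $e^{\mp\theta}B$ is orthogonal on $V_\pm$. For
$0<\delta\le1$, the metric
\[
 ds^2+e^{-2\delta s}|dx_+|^2+e^{2\delta s}|dx_-|^2
\]
on $\R\times\R^{2k}$ has $|\sec|\le\delta^2$. The map
$a(s,x)=(s+\theta/\delta,Bx)$ and the translations by $\varepsilon\Z^{2k}$
generate a free cocompact isometric action.

The subgroup $\langle a\rangle$ is malnormal, since $1-B^j$ is invertible for
$j\ne0$. Two normal geodesics of the $s$-axis that meet lie in a common totally
geodesic copy of the three-dimensional Sol geometry, scaled by $1/\delta$. So
the second hypothesis of Theorem~\ref{thm:malnormal} holds for a small absolute
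constant $\delta$. For small $\varepsilon$, both the diameter of the quotient
and the length of the geodesic are at most $2\theta/\delta\le C/n$.
\end{example}

\begin{remark}
The second alternative of Theorem~\ref{thm:log} is where our method stops.
Lemma~\ref{lem:powers} needs at least $n\log n$ powers of a geodesic, and the
trace formula controls only lengths up to about $1/n$. We therefore need a
systole shorter than about $n^{-2}$. A diameter of order $1/\log n$ guarantees
only a systole shorter than $1/(n\log n)$. Excluding the intermediate range
would give $\diam M\ge c/\log n$ for all closed hyperbolic manifolds.
\end{remark}

\begin{thebibliography}{99}\small

\bibitem{AW} I.~Adeboye and G.~Wei, \emph{On volumes of hyperbolic orbifolds},
Algebr. Geom. Topol. 12 (2012), 215--233.

\bibitem{Bel} M.~Belolipetsky, \emph{Hyperbolic orbifolds of small volume},
Proc. ICM 2014; arXiv:1402.5394.

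\bibitem{BM} P.~E.~Blanksby and H.~L.~Montgomery, \emph{Algebraic integers near
the unit circle}, Acta Arith. 18 (1971), 355--369.

\bibitem{BK} P.~Buser and H.~Karcher, \emph{Gromov's almost flat manifolds},
Ast\'erisque 81 (1981).

\bibitem{Chavel} I.~Chavel, \emph{Eigenvalues in Riemannian geometry}, with a
chapter by B.~Randol, Academic Press, 1984.

\bibitem{CY} J.~Cheeger and S.-T.~Yau, \emph{A lower bound for the heat kernel},
Comm. Pure Appl. Math. 34 (1981), 465--480.

\bibitem{CDZ} Z.~Chen, S.~Deng and H.~Zhang, \emph{A diameter gap for irreducible
compact symmetric spaces of fixed rank}, arXiv:2609.21535.

\bibitem{CE} H.~Cohn and N.~Elkies, \emph{New upper bounds on sphere packings I},
Ann. of Math. 157 (2003), 689--714.

\bibitem{CMS} D.~Cordero-Erausquin, R.~J.~McCann and M.~Schmuckenschl\"ager,
\emph{A Riemannian interpolation inequality \`a la Borell, Brascamp and Lieb},
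Invent. Math. 146 (2001), 219--257.

\bibitem{DM} A.~Delalande and Q.~M\'erigot, \emph{Quantitative stability of
optimal transport maps under variations of the target measure},
Duke Math. J. 172 (2023).

\bibitem{FP} M.~Fortier Bourque and B.~Petri, \emph{Kissing numbers of closed
hyperbolic manifolds}, arXiv:1905.11083; \emph{Linear programming bounds for
hyperbolic surfaces}, arXiv:2302.02540.

\bibitem{FH} S.~Friedland and S.~Hersonsky, \emph{Jorgensen's inequality for
discrete groups in normed algebras}, Duke Math. J. 69 (1993), 593--614.

\bibitem{GLLM} C.~Gorodski, C.~Lange, A.~Lytchak and R.~A.~E.~Mendes,
\emph{A diameter gap for quotients of the unit sphere},
J. Eur. Math. Soc. 25 (2023); arXiv:1903.12619.

\bibitem{Gromov} M.~Gromov, \emph{Manifolds of negative curvature},
J. Differential Geom. 13 (1978), 223--230.

\bibitem{GM} M.~Gromov and V.~D.~Milman, \emph{A topological application of the
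isoperimetric inequality}, Amer. J. Math. 105 (1983), 843--854.

\bibitem{Kellerhals} R.~Kellerhals, \emph{On the structure of hyperbolic
manifolds}, Israel J. Math. 143 (2004), 361--379.

\bibitem{LOT} J.~R.~Lee, S.~Oveis Gharan and L.~Trevisan, \emph{Multiway spectral
partitioning and higher-order Cheeger inequalities}, J. ACM 61 (2014).

\bibitem{Martin} G.~J.~Martin, \emph{Balls in hyperbolic manifolds},
J. London Math. Soc. 40 (1989), 257--264.

\bibitem{McCann} R.~J.~McCann, \emph{Polar factorization of maps on Riemannian
manifolds}, Geom. Funct. Anal. 11 (2001), 589--608.

\bibitem{OV} F.~Otto and C.~Villani, \emph{Generalization of an inequality by
Talagrand and links with the logarithmic Sobolev inequality},
J. Funct. Anal. 173 (2000), 361--400.

\bibitem{Strassen} V.~Strassen, \emph{The existence of probability measures with
given marginals}, Ann. Math. Statist. 36 (1965), 423--439.

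\bibitem{Villani} C.~Villani, \emph{Optimal transport: old and new},
Springer, 2009.

\bibitem{Wang} F.-Y.~Wang, \emph{Logarithmic Sobolev inequalities on noncompact
Riemannian manifolds}, Probab. Theory Related Fields 109 (1997), 417--424.

\end{thebibliography}
\end{document}
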